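# Dynamical comparison for all minimal amenable actions, and the dichotomy for crossed products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal amenable action of a countable group on a compact Hausdorff space has dynamical comparison. No assumption is made on the group, the stabilisers or the dimension of the space. This proves a conjecture of Gardella, Geffen, Kranz and Naryshkin. It follows that every simple nuclear crossed product $C(X)\rtimes_r G$ with $X$ compact metrizable is stably finite or purely infinite. It also follows that free minimal actions of infinite amenable groups with the small boundary property have $\mathcal Z$-stable crossed products. For minimal topologically free actions of exact groups on finite-dimensional spaces, we prove the same dichotomy without assuming that the action is amenable.

## 1. Introduction

Throughout, $G$ is a countable discrete group. A *$G$-space* is a nonempty compact Hausdorff space $X$ with an action of $G$, and $M_G(X)$ is its set of invariant Radon probability measures. The action is *amenable* if for every finite $F\subset G$ and $\varepsilon>0$ there are a finite $D\subset G$ and a continuous map $m\colon X\to\operatorname{Prob}(D)$ with $\|m_{gx}-gm_x\|_1<\varepsilon$ for all $g\in F$ and $x\in X$. Every action of an amenable group is amenable.

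For $A\subset X$ closed and $V\subset X$ open, write $A\prec V$ if $A$ is covered by finitely many open sets which have pairwise disjoint translates inside $V$. Following Kerr [Ke], the action has *dynamical comparison* if $A\prec V$ whenever $A$ is a closed subset of an open set $U$, the set $V$ is nonempty, and $\mu(U)<\mu(V)$ for all $\mu\in M_G(X)$.

Kwaśniewski and Szymański [KS] unified many criteria which deduce pure infiniteness of a crossed product from paradoxicality of the action. The question behind these criteria is whether such a hypothesis is needed at all, or whether the absence of invariant measures is enough. For general simple nuclear C\*-algebras, the absence of traces is not enough [Rø]. Gardella, Geffen, Kranz and Naryshkin conjectured that all minimal amenable actions of nonamenable groups have comparison [GGKN, Conjecture D]. Problems XXXII(2) and XXXIII of [STW] ask for the resulting $\mathcal Z$-stability, and for comparison for free minimal amenable actions of arbitrary groups.

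**Previous results.** On spaces of arbitrary dimension, comparison was known for special classes of groups. These include groups of polynomial growth [Na] and groups with paradoxical towers, such as acylindrically hyperbolic groups [GGKN].

The zero-dimensional case was settled recently. Glasner and Liu [GL] treated all amenable groups. Elek and Timár [ET] treated minimal amenable ample groupoids that are principal, and Liu, Ma and Wu [LMW] treated them without assuming principality.

Amenability of the action cannot be omitted, by examples of Boldrini and Prasad [BP]. For nonamenable actions of general groups, the known dichotomy theorems assume a regularity property of the type semigroup, such as almost unperforation [RS, KMP].

**New results.**

**Theorem A.** *Let $X$ be an amenable $G$-space. Let $A\subset X$ be closed, and let $V\subset X$ be an open set meeting every orbit. Suppose $\mu(A)<\mu(V)$ for all $\mu\in M_G(X)$.*

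1. *$A$ is a union of $25$ closed sets $A_i$ with $A_i\prec V$.*
2. *If the action is minimal, then $A\prec V$.*

*In particular, every minimal amenable action has dynamical comparison.*

**Corollary B.** *Let $X$ be compact metrizable. If $G$ is nonamenable and acts amenably, minimally and topologically freely on $X$, then $C(X)\rtimes_rG$ is a Kirchberg algebra satisfying the UCT. Hence a simple nuclear crossed product $C(X)\rtimes_rG$ is stably finite if $G$ is amenable, and purely infinite otherwise.*

*Proof.* An amenable action of a nonamenable group has no invariant probability measure. A minimal topologically free action with comparison and no invariant measure has a purely infinite simple crossed product [Ma]. Nuclearity is equivalent to amenability of the action, which also gives the UCT. For amenable actions, simplicity is equivalent to minimality together with topological freeness. See [GGKN, §§1–2] for these standard facts. If $G$ is amenable, an invariant measure gives a faithful trace. ∎

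**Corollary C.** *Every free minimal action of an infinite amenable group on a compact metrizable space with the small boundary property is almost finite, and its crossed product is $\mathcal Z$-stable.*

*Proof.* For free actions, almost finiteness is equivalent to comparison together with the small boundary property [KSz, Theorem 6.1]. For free minimal actions it implies $\mathcal Z$-stability [Ke, Theorem 12.4]. ∎

Corollary C was anticipated in [KSz], and was proved in [GL] under the stronger *topological* small boundary property.

The next theorem covers actions for which comparison itself can fail. It removes the almost unperforation hypothesis from the pure infiniteness criterion in [RS, Theorem 5.4].

**Theorem D.** *Let $G$ be exact and let $Y$ be a metrizable $G$-space.*

1. *If $Y$ is finite-dimensional and the action is minimal and topologically free, then $C(Y)\rtimes_rG$ is stably finite if $M_G(Y)\neq\varnothing$, and purely infinite otherwise.*
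2. *If $Y$ is the Cantor set and the action is topologically free on every closed invariant subset, then $C(Y)\rtimes_rG$ is purely infinite if and only if it is traceless.*

**Method.** Matching arguments in positive dimension create overlaps along boundaries, and these must be paid for. The proof has three parts.

- In a factor generated by functions supported in a set $W$, all the boundaries in any one finite construction fit into boundedly many copies of $W$ (§3).
- On such a factor one can cancel large multiplicities at the cost of boundedly many copies of $W$, however many steps this takes (Theorem 4.5, proved in §§5–6).
- The comparison problem can be moved to such a factor, with $W$ arbitrarily small (§§7–8). For nonamenable groups, two functions supported in $W$ already exclude all invariant measures.

The counts of §2 are a version of the type semigroups studied in [KMP]. Repeated halving of a multiplicity, preceded by making an unmatched remainder very small, is also the strategy of [GL] in dimension zero. Treating short cycles and trees separately is familiar from distributed algorithms for sinkless orientations [GS]. Lemma 8.1 is a variant of the greedy argument in [Na].

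## 2. Counts and systems

A *count* on a $G$-space $Y$ is a bounded function $Y\to\{0,1,2,\dots\}$. The upper semicontinuous (usc) counts are the finite sums of indicators of closed sets. The lower semicontinuous (lsc) counts are the finite sums of indicators of open sets.

For a usc count $a$ and any count $b$, write $a\to b$ if there are finitely many closed sets $C_i$ and elements $g_i\in G$ with
$$a\le\sum_i1_{C_i},\qquad \sum_i1_{g_iC_i}\le b .$$
Write $a\preceq b$ if there is a chain $a=a_0\to a_1\to\dots\to a_n=b$ in which all terms except possibly the last are usc.

The inequality $a\le b$ implies $a\preceq b$. Relations $\preceq$ can be added, composed, and pulled back along factor maps. If $a\preceq b$, then $a\preceq b'\le b$ for some usc $b'$. We record two elementary facts.

**(2.1)** If $ka\le b+c$ with $k\ge1$, then $a\le\lfloor b/k\rfloor+c$.

**(2.2)** If $a\preceq k1_W$ and $V$ contains $k$ disjoint translates of $W$, then $a\preceq1_V$.

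Suppose $\sum1_{g_iC_i}\le u$, with $C_i$ closed and $u$ lsc. The same inequality then holds for sufficiently small closed neighbourhoods of the $C_i$, because the compact sets on which it fails decrease to $\varnothing$ as the neighbourhoods shrink. We call this *swelling*.

**Lemma 2.1.** *Suppose $\sum_i1_{C_i}\le\sum_j1_{U_j}$, for finitely many closed sets $C_i$ and open sets $U_j$. Then $C_i=\bigcup_jC_{ij}$ with closed sets $C_{ij}\subset U_j$ which are pairwise disjoint for each fixed $j$.*

*Proof.* Put $u=\sum_{j>1}1_{U_j}$. The set $Q=\{\sum_i1_{C_i}>u\}$ is closed and contained in $U_1$. On $Q$ the usc functions $1_{C_i}$ and $-u$ have constant sum $1$, so each is continuous on $Q$. Hence $Q$ has a partition into closed sets $Q_i\subset C_i$.

Choose open sets $O_i\supset Q_i$ with pairwise disjoint closures in $U_1$, and put $C_{i1}=C_i\cap\overline{O_i}$. Then $\sum_i1_{C_i\setminus O_i}\le u$. Now use induction on the number of sets $U_j$. ∎

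**Lemma 2.2.** *If $a\preceq u$ and $u$ is lsc, then $a\to u$.*

*Proof.* It suffices to shorten a chain $a\to b\to u$, with witnesses $(C_i,g_i)$ and $(D_j,h_j)$. Swell the $D_j$ to open sets $U_j$ with $\sum1_{h_jU_j}\le u$. Apply Lemma 2.1 to $\sum1_{g_iC_i}\le\sum1_{U_j}$, obtaining sets $C_{ij}$. The pairs $(g_i^{-1}C_{ij},h_jg_i)$ witness $a\to u$. ∎

Thus $1_A\preceq1_V$ implies $A\prec V$. By Lemma 2.1, $1_A\preceq k1_V$ implies that $A$ is a union of $k$ closed sets $A_i\prec V$.

**Sheets.** Let $\Gamma=G\times\mathbb Z$ act on $\tilde Y=Y\times\mathbb Z$. All open subsets of $\tilde Y$ that we choose are relatively compact. Everything above applies to compactly supported counts on $\tilde Y$. For relatively compact $K\subset\tilde Y$ define a count on $Y$ by
$$[K](y)=|K\cap(\{y\}\times\mathbb Z)|.$$
Every usc count is $[K]$ for a compact $K$, and every lsc count is $[U]$ for an open $U$. Lemma 2.2 and two swellings give the following.

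**(2.3)** Suppose $e+\sum_i[Z_i]\preceq u$, with $e$ usc, $Z_i$ compact and $u$ lsc. Then the same holds for sufficiently small compact neighbourhoods of the $Z_i$.

A *system* is a finite family $\mathcal E=(E_i,g_i)_{i\in I}$ of compact sets $E_i\subset\tilde Y$ and labels $g_i\in\Gamma$. Its *edges* are the pairs $(i,y)$ with $y\in E_i$. Such an edge has *source* $y$ and *target* $g_iy$. We view $\mathcal E$ as a bipartite multigraph, with sources and targets in separate copies of $\tilde Y$. Put
$$\operatorname{out}=\sum_i1_{E_i},\qquad \operatorname{in}=\sum_i1_{g_iE_i}.$$
A *subsystem* is obtained by replacing each $E_i$ by a closed subset.

If $\operatorname{out}\ge d1_P$ and $\operatorname{in}\le q1_U$, with $P$ compact, then $d[P]\preceq q[U]$. For open $U$ the converse holds.

**(2.4)** If $d[P]\preceq q[U]$, with $P$ compact and $U$ open, then there is a system with $\operatorname{out}\ge d1_P$ and $\operatorname{in}\le q1_U$.

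To see this, identify $Y$ with $Y\times\{0\}$. Then $d1_P\to d[P]\preceq b\le q[U]$ for some usc $b$, and $b\to q1_U$ by Lemma 2.1. Now apply Lemma 2.2 on $\tilde Y$.

## 3. The cost of boundaries

The *wall* of a continuous function $\varphi$ with values in $[0,1]$ is $\partial\varphi=\overline{\{0<\varphi<1\}}$.

**Definition 3.1.** An lsc count $w$ is a *wall cost* for $Y$ if the following holds. For every finite family of pairs $C_i\subset V_i$, with $C_i$ closed and $V_i$ open, there are continuous $\varphi_i\colon Y\to[0,1]$ with
$$\varphi_i|_{C_i}=1,\qquad \operatorname{supp}\varphi_i\subset V_i,\qquad \sum_i1_{\partial\varphi_i}\preceq w .$$

We call the $\varphi_i$ *cutoffs* for the pairs. Working sheet by sheet, we also obtain cutoffs for compact subsets of open sets in $\tilde Y$, with $\sum_i[\partial\varphi_i]\preceq w$. The bound does not depend on the number of pairs.

**Lemma 3.2.**

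1. *If the translates of $f_1,\dots,f_k\in C(Y,\mathbb R)$ separate the points of $Y$, then $\sum_j1_{\{f_j\ne0\}}$ is a wall cost.*
2. *If $Y$ is metrizable, $\dim Y\le n$, and the open set $W$ meets every orbit, then $n1_W$ is a wall cost.*

*Proof.* (1) Call a finite intersection of sets $\{y:f_j(gy)>t\}$ and $\{y:f_j(gy)<t\}$ a *box*. Boxes form a base. Cover each $C_i$ by finitely many boxes contained in $V_i$. For some $\delta>0$, they still cover after every defining inequality is tightened by $\delta$.

For each occurrence of an inequality, choose a nondegenerate closed interval $J$ strictly between the old threshold and the tightened one. Choose all these intervals pairwise disjoint and not containing $0$. Replace the inequality by a function $\rho(f_j(gy))$, where $\rho$ passes linearly between $0$ and $1$ across $J$ and equals $1$ on the side where the inequality holds.

Take minima over the inequalities of a box, and then maxima over the boxes covering $C_i$. This defines $\varphi_i$. Its wall lies in the union of the corresponding sets $g^{-1}f_j^{-1}(J)$. For fixed $j$, the sets $f_j^{-1}(J)$ are pairwise disjoint subsets of $\{f_j\neq0\}$. This proves (1).

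(2) Write each $C_i$ as a finite union of translates of closed subsets of $W$. By translating back and taking maxima of cutoffs, we reduce to the case in which all $V_i\subset W$.

Choose Urysohn functions $\psi_i$ for the $N$ pairs. Since $\dim Y\le n$, the map $\psi=(\psi_i)\colon Y\to\mathbb R^N$ has an arbitrarily close approximation $\psi'$ with image in a polyhedron of dimension at most $n$. After a small generic translation, no point of this polyhedron has $n+1$ coordinates equal to $1/2$. Hence, for a small closed interval $J$ around $1/2$, no point of $Y$ lies in more than $n$ of the sets $\{\psi_i'\in J\}\subset W$. Put $\varphi_i=\rho\circ\psi'_i$, where $\rho$ rises from $0$ to $1$ across $J$. ∎

**Lemma 3.3.** *Let $w$ be a wall cost, and let a compact set $P\subset\tilde Y$ be covered by open subsets of $\tilde Y$. There are finitely many compact sets $K_\lambda$, open sets $O_\lambda\supset K_\lambda$, and a compact set $R$ such that:*

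- *the sets $\overline{O_\lambda}$ are pairwise disjoint, and each lies in a member of the cover;*
- *$P\cup\bigcup_\lambda\overline{O_\lambda}\subset R\cup\bigcup_\lambda K_\lambda$;*
- *$[R]\preceq w$.*

*For finitely many such sets and covers, the sum of the counts $[R]$ can be made $\preceq w$.*

*Proof.* Write $P=C_1\cup\dots\cup C_N$ with each $C_\lambda$ compact and contained in a member of the cover. Choose cutoffs $\varphi_\lambda$ for these pairs, simultaneously for all the given sets. Put
$$\psi_\lambda=\min(\varphi_\lambda,1-\varphi_1,\dots,1-\varphi_{\lambda-1}).$$
Take $K_\lambda=\{\psi_\lambda=1\}$, $O_\lambda=\{\psi_\lambda>2/3\}$ and $R=\bigcup_\lambda\partial\varphi_\lambda$. Outside $R$, all the functions involved take only the values $0$ and $1$. The claims follow. ∎

## 4. Systems without short cycles

**In §§4–6 we fix a metrizable $G$-space $Y$, a wall cost $w$ for $Y$, and a factor map $X\to Y$ with $X$ amenable.** The action on $Y$ need not be amenable. All matchings and cutoffs will be constructed on $Y$. We use the same notation for sets and systems on $\tilde Y$ and their pullbacks to $\tilde X$.

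**Definition 4.1.** A system is *$\varepsilon$-arboreal* if there is a continuous function $p$ from the edges of its pullback to $\tilde X$ to $[0,1]$ such that, for every $x\in\tilde X$,
$$\sum_{e\text{ has target }x}p(e)<1+\varepsilon,\qquad \sum_{e\text{ has source }x}(1-p(e))<1+\varepsilon .$$

In a rooted forest, one would set $p(e)=1$ exactly when the source of $e$ is the parent of its target.

The property passes to subsystems. It also survives sufficiently small swellings of the $E_i$: extend $p$ by Tietze's theorem and use the compactness argument of §2.

A word $(i_1,j_1,\dots,i_n,j_n)$ in $I$ is *reduced* if consecutive letters differ. Its *partial labels* are $h_0=1$ and $h_l=g_{j_l}^{-1}g_{i_l}h_{l-1}$. A reduced word defines a *walk* of length $n$ from $y$ to $h_ny$ if
$$h_{l-1}y\in E_{i_l},\qquad h_ly\in E_{j_l}\qquad(1\le l\le n).\tag{4.1}$$
The walk is a *cycle* if $n\ge1$ and $h_n=1$ in $\Gamma$.

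**Lemma 4.2.** *Given labels $(g_i)_{i\in I}$ and $\varepsilon>0$, there is $\ell$ such that every system with these labels and no cycle of length at most $\ell$ is $\varepsilon$-arboreal.*

*Proof.* By amenability of $X$ and of $\mathbb Z$, there are a finite $D\subset\Gamma$ and a continuous $m\colon\tilde X\to\operatorname{Prob}(D)$ with $\sum_i\|m_{g_ix}-g_im_x\|_1<\varepsilon$ for all $x$. Put $\ell=|D|$.

For $z\in\tilde X$, form a finite bipartite multigraph $H_z$. It has an edge $(i,h)$ from a source $h\in\Gamma$ to a target $g_ih$ whenever $g_ih\in D$ and $hz\in E_i$. A circuit in $H_z$ would give a cycle of length at most $\ell$. So $H_z$ is a forest.

Root its components. Put $r(i,h)=1$ if $(i,h)$ is an edge whose source is the parent of its target, and $r(i,h)=0$ otherwise. Then
$$\sum_ir(i,g_i^{-1}k)\le1\quad(k\in D),\qquad \sum_{i:\,(i,h)\in H_z}(1-r(i,h))\le1\quad(h\in\Gamma).\tag{4.2}$$
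The $E_i$ are closed, so $H_{z'}\subset H_z$ for $z'$ near $z$. The same $r$ therefore satisfies (4.2) at $z'$. Since the conditions are convex, a partition of unity gives $[0,1]$-valued functions $r_z$, continuous in $z$, which satisfy (4.2) at every $z$.

Define
$$p(i,x)=\sum_{h\in g_i^{-1}D}m_{g_ix}(g_ih)\,r_{h^{-1}x}(i,h).$$
The sum of $p$ over the edges with target $x$ is at most
$$\sum_{k\in D}m_x(k)\sum_ir_{k^{-1}x}(i,g_i^{-1}k)\le1 .$$
For the sum of $1-p$ over the edges with source $x$, replace $m_{g_ix}(g_ih)$ by $m_x(h)$. The total error is less than $\varepsilon$, and the resulting sum is
$$\sum_hm_x(h)\sum_{i:\,(i,h)\in H_{h^{-1}x}}\bigl(1-r_{h^{-1}x}(i,h)\bigr)\le1 .\qquad∎$$

**Lemma 4.3 (splitting).** *Suppose an $\varepsilon$-arboreal system has $\operatorname{out}\ge Md1_Q$ and $\operatorname{in}\le q1_U$, with $Q$ compact and $U$ open. Then there are a compact $P$ with $[P]=M[Q]$ and an $\varepsilon$-arboreal system with $\operatorname{out}\ge d1_P$ and $\operatorname{in}\le q1_U$.*

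*Proof.* Swell the $E_i$ to open sets $V_i$ such that $(\overline{V_i},g_i)$ still satisfies the hypotheses. Apply Lemma 2.1 to $Md$ copies of $Q$ and the sets $V_i$, and collect the copies into $M$ groups of size $d$. This gives closed sets $E_{i,1},\dots,E_{i,M}\subset Q\cap V_i$, pairwise disjoint for each $i$, with $\sum_i1_{E_{i,n}}\ge d1_Q$ for each $n$.

Choose $t_1,\dots,t_M\in\mathbb Z\subset\Gamma$ with the sets $t_nQ$ disjoint. Take $P=\bigcup_nt_nQ$ and the system $(t_nE_{i,n},g_it_n^{-1})$. Its edges inject into those of the swollen system. The injection preserves targets, and sends edges with a common source to edges with a common source. So the function $p$ can be reused. ∎

**Definition 4.4.** A *$(q,d)$-piece* is a pair $(Q,Z)$ of compact subsets of $\tilde Y$ for which there is a $(1/d)$-arboreal system with $\operatorname{out}\ge d1_Q$ and $\operatorname{in}\le q1_Z$. Here $q,d\ge1$.

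Put $\Phi_0(q)=2q+10$. Let $\unlhd$ be the smallest preorder on usc counts on $Y$ which is compatible with addition, contains $\preceq$, and satisfies $[Q]\unlhd[Z]$ for every $(q,d)$-piece with $d\ge\Phi_0(q)$.

In a system defining such a piece, call an edge over $\tilde X$ *selected* if $p(e)\ge3/5$. Since $d\ge12$, we have:

**(4.3)** Selected edges have distinct targets, and each source has at most two unselected edges.

The selected edges form a closed set, and they witness $[Q]\preceq[Z]$ on $X$. Consequently:

**(4.4)** If $a\unlhd b$, then $a\preceq b$ after pulling back to $X$.

The following is the main technical result.

**Theorem 4.5.** *For every $n$ there is $T\geq 1$ with the following property. If $a$ is usc, $u$ is lsc and $Ta\preceq nu$ on $Y$, then there is a usc count $c$ with*
$$a\unlhd c\preceq u+11w .$$

## 5. Halving

We first show that sources connected to cycles can be matched.

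**Lemma 5.1.** *Let $\mathcal E$ be a system with $\operatorname{in}\le2\cdot1_U$, where $U$ is open, and let $K$ be compact. Suppose that from every point of $K$ there is a walk, possibly of length $0$, to a point outside $K$ or to the starting point of a cycle. Then $[K]\preceq[U]+w$.*

*Proof.* **Step 1: removing walls.** Swell the $E_i$ to open sets $V_i$ with $\sum1_{g_iV_i}\le2\cdot1_U$. Choose cutoffs $\varphi_i$ for $E_i\subset V_i$, and put
$$K'=K\setminus\bigcup_i\{0<\varphi_i<1\}.$$
Since $[K]\le[K']+\sum[\partial\varphi_i]$, it suffices to prove $[K']\preceq[U]$. We may assume $K'\ne\varnothing$.

The sets $C_i=K'\cap\{\varphi_i=1\}$ are clopen in $K'$. Let $\mathbf E=\bigsqcup_iC_i$ be the edge space of the system $(C_i,g_i)$. Let $\mathbf E_2$ be the closed set of edges that share their target with another edge. Let $\sigma$ be the continuous involution of $\mathbf E_2$ exchanging these two edges.

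Call a subset $F\subset K'$ *saturated* if every edge $e\in\mathbf E$ with source in $F$ lies in $\mathbf E_2$ and $\sigma e$ has its source in $F$. Unions of saturated sets are saturated. So are closures, because the $C_i$ are clopen. Let $F$ be the largest saturated set; it is compact.

A walk of $\mathcal E$ starting in $F$ stays in $F$ and uses only edges of $\mathbf E$. Indeed, each target has at most two edges even after swelling, so the walk must follow $\sigma$. By hypothesis, every point of $F$ is therefore joined inside $F$ to a cycle contained in $F$.

**Step 2: generic weights.** For $j\ne i$ put $h_{ij}=g_j^{-1}g_i$ and $F_{ij}=F\cap C_i\cap h_{ij}^{-1}C_j$. For fixed $i$ these sets form a finite closed partition of $F\cap C_i$, so they are clopen in $F$. The element $h_{ij}$ maps $F_{ij}$ onto $F_{ji}$.

Let $\Omega$ be the space of connected components of $F$. It is compact, metrizable and zero-dimensional. The $h_{ij}$ descend to homeomorphisms $\Omega_{ij}\to\Omega_{ji}$ between clopen subsets.

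Make $\Omega$ into a multigraph by joining the half-edge $(i,z)$ to the half-edge $(j,h_{ij}z)$ for $z\in\Omega_{ij}$. By Step 1, every component of this multigraph contains a nontrivial closed walk without backtracking. Hence every component contains a circuit, possibly a loop.

The real line contains a Cantor set which is linearly independent over $\mathbb Q$. Choose a continuous injection $(i,z)\mapsto c_i(z)$ of $I\times\Omega$ into it. Regard each $c_i$ as a function on $F$, and extend it continuously to $K'$.

**Step 3: a separation argument.** Let $\Theta$ be the space of $\theta\in C(\mathbf E,\mathbb R)$ with $\theta\circ\sigma=-\theta$ on $\mathbf E_2$. Define $\Delta\colon\Theta\to C(K',\mathbb R)$ by
$$\Delta\theta(y)=\sum_{i:\,y\in C_i}e^{c_i(y)}\theta(i,y).$$
We claim that some $\Delta\theta$ is strictly positive.

Otherwise, by the Hahn–Banach theorem, a probability measure $\mu$ on $K'$ annihilates $\Delta\Theta$. The measure $\eta=\bigsqcup_ie^{c_i}\mu|_{C_i}$ on $\mathbf E$ then annihilates $\Theta$. Since $\Theta$ contains all functions vanishing on $\mathbf E_2$, the measure $\eta$ is supported on $\mathbf E_2$. By Tietze's theorem it is $\sigma$-invariant. Thus $\operatorname{supp}\mu$ is saturated, and so lies in $F$.

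The image $\bar\mu$ of $\mu$ on $\Omega$ satisfies
$$\bar\mu(h_{ij}B)=\int_Be^{c_i(z)-c_j(h_{ij}z)}\,d\bar\mu(z)\qquad(B\subset\Omega_{ij}\text{ Borel}).$$
Suppose $z$ lies on a circuit. The composite of the maps around this circuit fixes $z$. The chain rule gives its Jacobian at $z$ as the exponential of a nonempty signed sum of values of $c$ at distinct half-edges. By linear independence, this Jacobian is not $1$.

On the other hand, each of the countably many composites has Jacobian $1$ almost everywhere on its fixed set. So the points on circuits form a null set. The maps $h_{ij}$ preserve null sets, and every component contains a circuit. Hence $\bar\mu(\Omega)=0$, a contradiction.

Now take $\theta$ with $\Delta\theta>0$. For small $\delta>0$, the closed sets $\{y\in C_i:\theta(i,y)\ge\delta\}$ cover $K'$. Their translates by the $g_i$ lie in $U$, and are disjoint because $\theta\circ\sigma=-\theta$. Thus $[K']\preceq[U]$. ∎

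**Proposition 5.2.** *Let $a$ be usc and $u$ lsc, and suppose $kd\,a\preceq2u$ with $k,d\ge1$. Then there are a usc count $b$ and a $(2,d)$-piece $(Q,Z)$ such that*
$$a\le b+[Q],\qquad kb+[Z]\preceq u+3w .$$

*Proof.* Write $ka=[P]$ and $u=[U]$. By (2.4) there is a system $\mathcal E$ with $\operatorname{out}\ge d1_P$ and $\operatorname{in}\le2\cdot1_U$. Swell the $E_i$ to open sets $V_i$ with $\sum1_{g_iV_i}\le2\cdot1_U$. Take $\ell$ from Lemma 4.2 for these labels and $\varepsilon=1/d$.

Let $\omega=(i_1,j_1,\dots,i_n,j_n)$ run over the reduced words with $1\le n\le\ell$ and $h_n=1$. The partial labels $h_l$ depend on $\omega$. Let $C_\omega$ be the compact set of points $y$ satisfying (4.1). Let $V_\omega\supset C_\omega$ be the open set defined by the same conditions with $V_i$ in place of $E_i$. Choose cutoffs $\varphi_\omega$ for these pairs, and numbers
$$0<s_0<t_0<s_1<t_1<\dots<s_\ell<t_\ell<1 .$$
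Taking unions over all $\omega$ and $0\le l\le n$, put
$$K=\bigcup h_l\{\varphi_\omega\ge s_l\},\qquad O=\bigcup h_l\{\varphi_\omega>s_l\},\qquad K_1=\bigcup h_l\{\varphi_\omega\ge t_l\}.$$
Put also $K_2=K_1\setminus\bigcup_\omega\{0<\varphi_\omega<1\}$. Then $K_2\subset K_1\subset O\subset K$.

The set $K\setminus K_1$ is covered by the sets $h_l\{s_l\le\varphi_\omega\le t_l\}$. For fixed $\omega$, the sets $\{s_l\le\varphi_\omega\le t_l\}$ are disjoint subsets of $\partial\varphi_\omega$. Hence
$$[K]\preceq[K_2]+2\sum_\omega[\partial\varphi_\omega].\tag{5.1}$$

Let $Q=P\setminus O$, and let $Z$ be the set of targets of the subsystem $(E_i\cap Q,g_i)$. Since $Q$ misses every $C_\omega$, this subsystem has no cycle of length at most $\ell$. So $(Q,Z)$ is a $(2,d)$-piece.

Let $\mathcal E'$ be the system, with the same labels as $\mathcal E$, whose set of edges consists of all
$$(i_l,h_{l-1}y)\ \text{ and }\ (j_l,h_ly),\qquad\text{where }1\le l\le n\text{ and }\varphi_\omega(y)\ge t_l .$$
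These are edges of the swollen family $(V_i,g_i)$, and their sources lie in $K_1$. Each target of $\mathcal E'$ has two edges in $\mathcal E'$, so it has no edge from $Q$. Thus $\mathcal E'$ satisfies $\operatorname{in}\le2\cdot1_{U\setminus Z}$.

Every point of $K_2$ has the form $h_ly$ with $\varphi_\omega(y)\ge t_l$. It is joined to $y$ by a walk in $\mathcal E'$. If $\varphi_\omega(y)=1$, then $y$ starts a cycle of $\mathcal E'$. Otherwise $y\notin K_2$. Lemma 5.1 therefore gives $[K_2]\preceq[U\setminus Z]+w$.

With (5.1) this yields $[K]+[Z]\preceq u+3w$. Finally, $ka\le[K]+[Q]$, so (2.1) shows that $b=\lfloor[K]/k\rfloor$ works. ∎

## 6. Thinning

Each use of Proposition 5.2 leaves a piece behind. Simply applying $[Q]\unlhd[Z]$ to these pieces would make their costs accumulate. The next proposition avoids this.

For a function $\Phi\ge\Phi_0$ on the positive integers, a *$\Phi$-pair* is a finite sum of pairs of counts $([Q],[Z])$, each coming from a $(q,\Phi(q))$-piece. The value of $q$ may differ between summands. The empty sum is allowed.

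**Proposition 6.1.** *For every $k\ge1$ and $\Phi\ge\Phi_0$ there is $\Psi\ge\Phi_0$ with the following property. Let $(\alpha,\zeta)$ be a $\Psi$-pair, and suppose $e+\zeta\preceq u$, with $e$ usc and $u$ lsc. Then there are a usc count $b$ and a $\Phi$-pair $(\alpha',\zeta')$ such that*
$$\alpha\unlhd b+\alpha',\qquad e+kb\preceq u+w,\qquad \zeta'\preceq w .$$

*Proof.* For each $q$ define
$$M=2^q,\quad d_1=2kM,\quad n_j=M\Phi(qd_j),\quad d_{j+1}=4qn_j,\quad \Psi(q)=kq\,d_{q+1}^2 .$$
The $d_j$ are even and increasing. Moreover $\Psi(q)\ge kqd_q$, and $\Psi(q)\ge(d_j+1)n_j$ for $j\le q$.

By (2.3), the target sets $Z$ of the pieces in $(\alpha,\zeta)$ have open neighbourhoods $U$ with
$$e+\sum[\overline U]\preceq u .\tag{6.1}$$
We describe the construction for one $(q,\Psi(q))$-piece $(Q,Z)$. Lemma 3.3 will be applied to all the pieces simultaneously. Put $\varepsilon=1/\Psi(q)$.

**Step 1: colouring the sources.** Lemma 4.3 gives a compact $P$ with $[P]=k[Q]$, and an $\varepsilon$-arboreal system $(E_i,g_i)$ with $\operatorname{out}\ge qd_q1_P$ and $\operatorname{in}\le q1_U$.

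By Lemma 2.1 we can write $E_i=\bigcup_{j=1}^qE_{ij}$, where the compact sets $g_iE_{ij}$ are disjoint for each fixed $j$. Swell the $E_{ij}$ to open sets $V_{ij}$. Do this so that the sets $g_i\overline{V_{ij}}\subset U$ remain disjoint for each $j$, and the system $(\bigcup_j\overline{V_{ij}},g_i)_i$ remains $\varepsilon$-arboreal.

The sets $\bigcap_{i\in J}V_{ij}$, with $1\le j\le q$ and $|J|=d_j$, cover $P$. Apply Lemma 3.3 to this cover. For each resulting set $\overline{O_\lambda}$, choose a member of the cover containing it, indexed by $(j,J)$. Give its points the *colour* $j$ and the edges with indices in $J$.

Take unions by colour. We obtain compact sets $K_j$, open sets $O_j\supset K_j$ with disjoint closures, a compact set $R$, and an $\varepsilon$-arboreal system $\mathcal F$ with targets in $U$. They have the following properties.

- Each point of $\overline{O_j}$ is the source of exactly $d_j$ edges.
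- Distinct edges with sources in the same $\overline{O_j}$ have distinct targets.
- The set $N_j$ of targets of edges from $O_j$ is open.
- $P\subset R\cup\bigcup_jK_j$, and $\overline{O_j}=K_j\cup R_j$, where $R_j=R\cap\overline{O_j}$.
- Summed over all the pieces, $\sum[R]\preceq w$.

**Step 2: giving priority to small colours.** Let $S_j$ be the compact set of points of $K_j$ which have at least $d_j/2$ targets outside $N_1\cup\dots\cup N_{j-1}$. Put $S=\bigcup_jS_j$. The targets just counted are pairwise distinct as the point ranges over $S$. Therefore
$$kM[S]\preceq[\overline U].\tag{6.2}$$

**Step 3: derived systems.** For each $j$ form a system $\mathcal F_j$ as follows. Its edges are the pairs $(\xi,\xi')$ of edges of $\mathcal F$ with a common target, where $\xi$ has its source in $\bigcup_{l>j}K_l$ and $\xi'$ has its source in $\overline{O_j}$. The new edge runs from the source of $\xi$ to the source of $\xi'$. If $\xi,\xi'$ have indices $i,i'$, it has index $(i,i')$ and label $g_{i'}^{-1}g_i$. This system satisfies $\operatorname{in}\le qd_j$.

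Let $p$ witness that $\mathcal F$ is $\varepsilon$-arboreal, and put $p'(\xi,\xi')=p(\xi)$. Each $\xi$ has at most one partner $\xi'$ of colour $j$. So the sum of $1-p'$ at any source is less than $1+\varepsilon$. At a target $x$ of $\mathcal F_j$, the sum of $p'$ is at most
$$\sum_{\xi'\text{ has source }x}\bigl(1+\varepsilon-p(\xi')\bigr)<1+(d_j+1)\varepsilon\le1+1/n_j .$$
Thus $\mathcal F_j$ is $(1/n_j)$-arboreal.

Let $A_j$ be the compact set of points with at least $n_j$ edges of $\mathcal F_j$ ending in $K_j$. Define $B_j$ in the same way using $R_j$. Both $(A_j,K_j)$ and $(B_j,R_j)$ are $(qd_j,n_j)$-pieces. In particular, $[A_j]\unlhd[K_j]$.

A point of $K_l\setminus S_l$ has more than $d_l/2$ targets in $\bigcup_{j<l}N_j$. For some $j<l$ it therefore has at least $d_l/(2q)\ge2n_j$ edges in $\mathcal F_j$. Hence it belongs to $A_j\cup B_j$.

Put $\kappa_l=\sum_{j\le l}[K_j]$ and $\tau_l=[S_l]+\sum_j[B_j\cap K_l]$. We have shown that
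$$[K_l]\le\tau_l+\sum_{j<l}[A_j]\unlhd\tau_l+\kappa_{l-1}.$$
So $\kappa_l\unlhd2\kappa_{l-1}+\tau_l$, and induction gives
$$\kappa_q\unlhd M[S]+\sum_jM[B_j].\tag{6.3}$$

**Step 4: conclusion.** Since $k[Q]\le[R]+\kappa_q$, relations (2.1) and (6.3) give
$$[Q]\unlhd\bigl(\lfloor[R]/k\rfloor+M[S]\bigr)+\sum_jM[B_j].$$
Let $b$ be the sum of the bracketed terms over all the pieces. By (6.1) and (6.2), $e+kb\preceq u+w$.

Lemma 4.3 turns $(B_j,R_j)$ into a $(qd_j,\Phi(qd_j))$-piece. Its source count is $M[B_j]$, and its target set lies in any prescribed neighbourhood of $R_j$. Let $(\alpha',\zeta')$ be the sum of all the resulting pairs. The sum of all the $[R_j]$ is at most $\sum[R]\preceq w$. By (2.3), the neighbourhoods can be chosen so that $\zeta'\preceq w$. ∎

**Proof of Theorem 4.5.** We prove the following by induction on $r\ge0$.

> There are $k$ and $\Phi$ such that, whenever $ka\preceq2^ru+10w$ and $(\alpha,\zeta)$ is a $\Phi$-pair with $\zeta\preceq w$, there is a usc $c$ with $a+\alpha\unlhd c\preceq u+11w$.

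The theorem follows by taking $2^r\ge n$ and $\alpha=\zeta=0$.

For $r=0$, take $k=1$, $\Phi=\Phi_0$ and $c=a+\zeta$.

Suppose $k$ and $\Phi$ work for $r$, and take $\Psi$ from Proposition 6.1. We show that $k\Psi(2)$ and $\Psi$ work for $r+1$. Assume
$$k\Psi(2)\,a\preceq2(2^ru+5w),$$
and let $(\alpha,\zeta)$ be a $\Psi$-pair with $\zeta\preceq w$. Proposition 5.2 gives a usc count $b_1$ and a $\Psi$-pair $(\alpha_1,\zeta_1)$ with
$$a\le b_1+\alpha_1,\qquad kb_1+\zeta_1+\zeta\preceq2^ru+9w .$$
Apply Proposition 6.1 to $(\alpha+\alpha_1,\zeta+\zeta_1)$ with $e=kb_1$. We obtain $b_2$ and a $\Phi$-pair $(\alpha',\zeta')$ with
$$a+\alpha\unlhd(b_1+b_2)+\alpha',\qquad k(b_1+b_2)\preceq2^ru+10w,\qquad \zeta'\preceq w .$$
The induction hypothesis finishes the proof. ∎

## 7. Theorem A for nonamenable groups

The *factor generated* by finitely many functions in $C(X,\mathbb R)$ is the spectrum of the unital C\*-algebra generated by their translates. It is metrizable, and Lemma 3.2(1) applies to it.

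Suppose an open set $W\subset X$ meets every orbit. By compactness:

**(7.1)** There is a continuous $\chi\colon X\to[0,1]$, vanishing outside $W$, such that $X$ is covered by finitely many, say $N$, translates of $\{\chi=1\}$.

**Lemma 7.1.** *Let $G$ be nonamenable, let $X$ be an amenable $G$-space, and let $\chi$ be as in (7.1). There is $f\in C(X,[-1,1])$ such that the factor generated by $\chi$ and $\chi f$ has no invariant probability measure.*

*Proof.* By nonamenability there is a finite $S\subset G$ with
$$h:=\inf_{P\in\operatorname{Prob}(G)}\sum_{s\in S}\|P-sP\|_1>0 .$$

Every $\mu\in\operatorname{Prob}(X)$ satisfies $\sum_s\|\mu-s\mu\|\ge h$. Indeed, let $m$ witness amenability for $S$ and $\delta$. Then $P=\int m_x\,d\mu$ satisfies $\|P-sP\|_1\le\|\mu-s\mu\|+\delta$ for $s\in S$, and $\delta>0$ is arbitrary.

Fix $\varepsilon>0$ with $2\varepsilon<h/(N|S|)$. By the minimax theorem there are $f_s\in C(X,[-1,1])$ such that
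$$\sum_s(\mu-s\mu)(f_s)>h-\varepsilon\qquad\text{for all }\mu\in\operatorname{Prob}(X).\tag{7.2}$$
Choose $P\in\operatorname{Prob}(G)$ such that the numbers $d_s=\|P-sP\|_1$ have sum less than $h+\varepsilon$. Choose $t\in S$ with $d_t\ge h/|S|$, and put $f=f_t$.

Suppose $\nu$ is an invariant probability measure on the factor generated by $\chi$ and $\chi f$. Then $\nu(\chi)\ge1/N$. Lift $\nu$ to some $\mu_0\in\operatorname{Prob}(X)$. Every translate $g\mu_0$ is also a lift of $\nu$. Put $\mu=\sum_gP(g)\,g\mu_0$. Then
$$\mu-s\mu=\sum_g(P-sP)(g)\,g\mu_0,$$
so $(\mu-s\mu)(f_s)\le d_s$ for every $s$.

For $s=t$ there is a better bound. We have $(\mu-t\mu)(\chi f)=0$, because $\chi f$ is defined on the factor. Also
$$|g\mu_0((1-\chi)f)|\le1-\nu(\chi)\le1-1/N\qquad(g\in G).$$
Thus $(\mu-t\mu)(f)\le(1-1/N)d_t$. Now (7.2) gives
$$h-\varepsilon<h+\varepsilon-\frac h{N|S|},$$
a contradiction. ∎

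**Lemma 7.2.** *If $M_G(Y)=\varnothing$, there is $L$ such that the constant counts satisfy $T\preceq L$ for all $T$.*

*Proof.* By the Hahn–Banach theorem, some finite sum $\sum_{i=1}^k(f_i-f_i\circ g_i)$ with $f_i\in C(Y,\mathbb R)$ is strictly positive. After scaling and adding constants, we may assume that it is at least $k+1$ and that $f_i\ge0$.

Put $c=\sum_i\lfloor f_i\circ g_i\rfloor$. Then $c+1\le\sum_i\lfloor f_i\rfloor\preceq c$. Iterating gives $T\le c+T\preceq c\le\max c$. ∎

**Proof of Theorem A for nonamenable $G$.** Let $W\subset X$ be any open set meeting every orbit. Choose $\chi$ by (7.1), and let $Y$ be the factor given by Lemma 7.1. Put $u=1_{\{\chi>0\}}$ on $Y$. By Lemma 3.2(1), $w=2u$ is a wall cost.

By Lemma 7.2 we have $T\preceq L\preceq LNu$ on $Y$ for all $T$. Theorem 4.5 and (4.4) now give
$$1_X\preceq23\cdot1_W\qquad\text{on }X .$$
Taking $W=V$ proves (1).

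Suppose the action is minimal. Since $X$ has no invariant measure, it is infinite, and so it has no isolated points. Every orbit therefore meets $V$ in infinitely many points. Hence some nonempty open set $W$ has $23$ disjoint translates in $V$. By (2.2), $X\prec V$. ∎

## 8. Theorem A for amenable groups

**Lemma 8.1.** *Let $a\le\hat a$ and $b\le\hat b$ be counts on a $G$-space, with $a,b$ usc and $\hat a,\hat b$ lsc. There are decreasing sequences of usc counts $a_n\le a$ and $b_n\le b$, and usc counts $c_n,c'_n$, such that*
$$a\le a_n+c_n,\quad c_n\preceq\hat b,\qquad b\le b_n+c'_n,\quad c'_n\preceq\hat a .$$
*Moreover, for each $g\in G$, the sets $g\{a_n>0\}$ and $\{b_n>0\}$ are disjoint for all large $n$.*

*Proof.* Using sheets, represent the counts by compact sets $A_0,B_0$ and open sets $\hat A_0\supset A_0$, $\hat B_0\supset B_0$. Enumerate $\Gamma=\{g_1,g_2,\dots\}$. At step $n$ write $g=g_n$, and choose an open set $O$ with
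$$A_{n-1}\cap g^{-1}B_{n-1}\subset O\subset\overline O\subset\hat A_{n-1}\cap g^{-1}\hat B_{n-1}.$$
Put
$$\begin{aligned}
C_n&=A_{n-1}\cap\overline O,& A_n&=A_{n-1}\setminus O,& \hat B_n&=\hat B_{n-1}\setminus gC_n,\\
C'_n&=B_{n-1}\cap g\overline O,& B_n&=B_{n-1}\setminus gO,& \hat A_n&=\hat A_{n-1}\setminus g^{-1}C'_n .
\end{aligned}$$
Then $A_n\subset\hat A_n$, $B_n\subset\hat B_n$ and $gA_n\cap B_n=\varnothing$. The sets $g_nC_n$ are pairwise disjoint in $\hat B_0$, and the sets $g_n^{-1}C_n'$ are pairwise disjoint in $\hat A_0$. Take $a_n=[A_n]$, $b_n=[B_n]$, $c_n=\sum_{i\le n}[C_i]$ and $c_n'=\sum_{i\le n}[C'_i]$. ∎

For the rest of this section $G$ is amenable. We use Dini's lemma in the following form: if a decreasing net of usc functions on a compact space has a negative infimum at each point, then some member of the net is negative everywhere.

**Lemma 8.2.** *Let $a$ be a usc count and $u$ an lsc count on $Y$, with $\nu(a)<\nu(u)$ for all $\nu\in M_G(Y)$. Then $La\preceq Lu$ for some $L\ge1$.*

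*Proof.* Some Følner set $F$ satisfies $\sum_{g\in F}a\circ g\le\sum_{g\in F}u\circ g$. Otherwise, a limit of empirical measures would be an invariant $\nu$ with $\nu(a-u)\ge0$, since $a-u$ is usc. Apply Lemma 2.1 to this inequality and translate the parts back. This gives $|F|a\preceq|F|u$. ∎

**Proposition 8.3.** *Let the open set $W\subset X$ meet every orbit. There is $\eta>0$ such that $1_A\preceq24\cdot1_W$ whenever $A$ is closed and $\mu(A)<\eta$ for all $\mu\in M_G(X)$.*

*Proof.* Take $\chi$ as in (7.1), with $X=\bigcup_{i=1}^Ng_i\{\chi=1\}$. Put $\eta=1/(4N^3)$. Given $A$, let
$$A'=\{\chi=1\}\cap\bigcup_ig_i^{-1}A .$$
Then $1_A\preceq N1_{A'}$, and $\mu(A')<N\eta$ for all $\mu\in M_G(X)$. By Dini's lemma there is a continuous $f\colon X\to[0,1]$ which equals $1$ on $A'$, vanishes outside $W$, and satisfies $\mu(f)<N\eta$ for all such $\mu$.

Let $Y$ be the factor generated by $\chi$ and $f$. It has the wall cost $w=1_{\{\chi>0\}}+1_{\{f>0\}}$, whose pullback is at most $2\cdot1_W$. Define counts on $Y$ by
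$$\begin{aligned}
a&=N1_{\{f=1\}},&\hat a&=N1_{\{f>1/2\}},&\bar a&=N1_{\{f\ge1/2\}},\\
u&=1_{\{\chi>1/2\}},&b&=1_{\{\chi\ge1/2\}},&\hat b&=1_{\{\chi>0\}}.
\end{aligned}$$
Since $G$ is amenable, every $\nu\in M_G(Y)$ lifts to an invariant measure on $X$. Hence $\nu(2\bar a)<4N^2\eta=1/N\le\nu(u)$. Lemma 8.2 gives $L$ with
$$2L\bar a\preceq Lu.\tag{8.1}$$

Apply Lemma 8.1 on $Y$ to $a\le\hat a$ and $b\le\hat b$. We claim that for every $j\ge1$ there is $n$ with
$$2^jLa_n\preceq Lu .\tag{8.2}$$
For $j=1$ this follows from (8.1).

Suppose (8.2) holds. By Lemma 2.2 it is witnessed in one step, by pairs $(C_i,h_i)$. Choose $n'\ge n$ so that every $h_i\{a_{n'}>0\}$ misses $\{b_{n'}>0\}$. Outside $\{b_{n'}>0\}$ we have $u\le b\le c'_{n'}$. Intersecting the $C_i$ with $\{a_{n'}>0\}$ therefore gives
$$2^jLa_{n'}\preceq Lc'_{n'}\preceq L\bar a .$$
Doubling this and using (8.1) proves the claim for $j+1$.

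The multiplicity $L$ on the right of (8.2) is fixed, while $j$ is arbitrary. By Theorem 4.5 and (4.4), some $a_n$ satisfies $a_n\preceq u+11w\le23\cdot1_W$ on $X$. Since $c_n\preceq\hat b\le1_W$, we conclude that
$$1_A\preceq a\le a_n+c_n\preceq24\cdot1_W .\qquad∎$$

**Proof of Theorem A for amenable $G$.** We first prove the following.

**(8.3)** Suppose $V'$ is open and $\mu(A)<\mu(V')$ for all $\mu\in M_G(X)$. Let $W$ be an open set meeting every orbit. Then $1_A\le a'+c$ for usc counts with $a'\preceq24\cdot1_W$ and $c\preceq1_{V'}$.

By regularity and Dini's lemma, there are an open $\hat A\supset A$ and a closed $B\subset V'$ with $\mu(\hat A)<\mu(B)$ for all $\mu\in M_G(X)$. Apply Lemma 8.1 to $1_A\le1_{\hat A}$ and $1_B\le1_{V'}$. The counts $a_n$ and $b_n$ are indicators of closed sets decreasing to sets $A_\infty$ and $B_\infty$, and $GA_\infty\cap B_\infty=\varnothing$.

Every invariant $\mu$ satisfies $\mu(B)\le\mu(b_n)+\mu(\hat A)$ for all $n$. Hence $\mu(B_\infty)>0$. If some invariant $\mu$ had $\mu(A_\infty)>0$, its normalised restriction to $GA_\infty$ would be an invariant measure vanishing on $B_\infty$. This is impossible.

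Thus $\mu(a_n)\downarrow0$ for every invariant $\mu$, and the convergence is uniform by Dini's lemma. Proposition 8.3 applies to $a_n$ for large $n$. This proves (8.3).

Taking $V'=W=V$ proves (1).

Now suppose the action is minimal. If $X$ is finite, it is a single orbit and (2) is immediate. Otherwise, choose $\delta>0$ with $\mu(A)+\delta<\mu(V)$ for all $\mu\in M_G(X)$; this is possible by semicontinuity and compactness. Choose a nonempty open $W$ whose closure has at least $\max(24,24/\delta)$ disjoint translates in $V$. Let $R$ be the union of $24$ of them. Then $\mu(R)\le\delta$ for all invariant $\mu$.

Apply (8.3) with $V'=V\setminus R$. By (2.2), $1_A\preceq1_R+1_{V'}=1_V$. ∎

## 9. Proof of Theorem D

Since $G$ is exact, it acts amenably on $\beta G$ [Oz]. So §§4–6 apply to the amenable extension $X=Y\times\beta G$. We show that the relation $\unlhd$ gives Cuntz comparison in the crossed product of $Y$ itself.

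Let
$$\mathcal B=C_0(\tilde Y)\rtimes_r\Gamma\cong(C(Y)\rtimes_rG)\otimes\mathcal K .$$
For each relatively compact open $U\subset\tilde Y$, fix $f_U\in C_0(\tilde Y)_+$ with $\{f_U>0\}=U$. For compact sets $Q,Z$, write $Q\sqsubseteq Z$ if for every open $V\supset Z$ there is an open $U\supset Q$ with $f_U\precsim f_V$ in $\mathcal B$. Here $\precsim$ is Cuntz subequivalence. The relation $\sqsubseteq$ is a preorder, and it is compatible with disjoint unions.

**Lemma 9.1.** *If $[Q]\unlhd[Z]$, then $Q\sqsubseteq Z$.*

*Proof.* First let $(Q,Z)$ be a $(q,d)$-piece with $d\ge2q+10$, defined by a system $(E_i,g_i)$. Let $V\supset Z$ be open. Swell the $E_i$ to compact neighbourhoods $\hat E_i$, keeping the system $(1/d)$-arboreal with $\operatorname{in}\le q1_V$.

Choose continuous functions $0\le\psi_i\le1$, supported in $\hat E_i$ and equal to $1$ near $E_i$. There is an open $U\supset Q$ at each point of which at least $d$ of the $\psi_i$ equal $1$. With $\lambda_g$ the canonical unitaries, put
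$$t=\sum_i\lambda_{g_i}\psi_i\in\mathcal B.$$

In the regular representation on $\ell^2(\Gamma)$ associated with $y\in\tilde Y$, we have
$$t\delta_h=\sum_i\psi_i(hy)\,\delta_{g_ih}.$$
Lift $y$ to $x\in\tilde X$. Write this operator as $t_1+t_2$, where $t_1$ collects the terms for which the edge $(i,hx)$ is selected.

By (4.3), the columns of $t_1$ have disjoint supports. Those with $hy\in U$ have norm at least $\sqrt{d-2}$. The matrix $t_2$ has column sums at most $2$ and row sums at most $q$, so $\|t_2\|\le\sqrt{2q}$. These representations form a faithful family, and hence
$$f_Ut^*tf_U\ge\bigl(\sqrt{d-2}-\sqrt{2q}\bigr)^2f_U^2 .$$
The constant is positive. Since all $g_i\hat E_i$ lie in $V$, we get $f_U\precsim t^*t\sim tt^*\precsim f_V$.

Next suppose $[Q]\preceq[Z]$, and let $V\supset Z$ be open. By (2.4) there is a system with $\operatorname{out}\ge1_Q$ and $\operatorname{in}\le1_V$. The same construction gives $f_Ut^*tf_U\ge f_U^2$, because now all columns have disjoint supports. So again $Q\sqsubseteq Z$.

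In particular, $\sqsubseteq$ depends only on counts. It defines an additive preorder on counts which contains all the generators of $\unlhd$. ∎

**Proof of Theorem D(1).** The crossed product is simple [AS]. An invariant measure gives a faithful trace, and hence stable finiteness.

Suppose $M_G(Y)=\varnothing$, and put $n=\dim Y$. Given a nonempty open $V$, choose a nonempty open $W$ with $11n+1$ disjoint translates in $V$. By Lemma 3.2(2), $w=n1_W$ is a wall cost. By Lemma 7.2 and minimality, there is $L$ with $T\preceq L1_W$ for all $T$.

Theorem 4.5 and (2.2) give $1_Y\unlhd1_Z$ for some closed $Z\subset V$. By Lemma 9.1, $1\precsim f_V$.

By topological freeness, every nonzero positive element of $C(Y)\rtimes_rG$ dominates a nonzero positive function in the Cuntz order [RS, Lemma 3.2]. It therefore dominates $1$. So the crossed product is purely infinite. ∎

**Proof of Theorem D(2).** We use two results of Rørdam and Sierakowski, both valid under our hypotheses.

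- Pure infiniteness implies tracelessness, and tracelessness implies that the clopen type semigroup has no nontrivial state [RS, Theorem 5.4].
- The crossed product is purely infinite if every nonzero projection of $C(Y)$ is properly infinite in it [RS, Theorem 4.1]; see also [KS, §4].

Suppose the crossed product is traceless, and let $E\subset Y$ be nonempty and clopen. By Tarski's theorem, the absence of nontrivial states gives $(n+1)1_E\preceq n1_E$ for some $n$. Iterating, $T\cdot(2\cdot1_E)\preceq n1_E$ for all $T$.

Since $Y$ is zero-dimensional, $w=0$ is a wall cost. Theorem 4.5 gives $2\cdot1_E\unlhd1_E$. By Lemma 9.1, $1_E\oplus1_E\precsim1_E$, so $1_E$ is properly infinite. ∎
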